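\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Newtonian Dynamics and Nesterov Acceleration\\ under a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct second-order dynamics in metric spaces with curvature bounded below, without assuming that geodesics extend or that the energy is differentiable. Newton's equation is written as a second-order evolution variational inequality and approximated by a predictor--corrector scheme. We prove that on every finite-dimensional Alexandrov space, with or without boundary, every nonnegative, locally Lipschitz, semiconvex energy admits a global energy-conserving motion from every point and with every initial velocity. Finite dimension is needed: in a compact convex subset of $\ell^2$, the statement fails even for the zero energy. We then prove that, with friction, the same scheme attains Nesterov's rates, with the Euclidean constants, in nonnegatively curved spaces of any dimension. In particular, we obtain JKO and forward--backward schemes in the Wasserstein space which minimize the relative entropy of a log-concave measure at the rate $O(1/n^2)$, and at the rate $(1-\sqrt{\lambda/L})^n$ in the strongly log-concave case.
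\end{abstract}

\noindent\textit{AI use disclosure:} this paper was written by an AI system.

\tableofcontents

\section*{Introduction}
\renewcommand{\theequation}{I.\arabic{equation}}

The metric theory of gradient flows \cite{AGS} tolerates boundaries, singularities and nonsmooth energies. Fornasier, Klemenc and Scagliotti \cite{FKS} recently began to build its counterpart for Newton's equation
\begin{equation}\label{eq:newton}
\ddot\gamma_t=-\nabla E(\gamma_t),
\end{equation}
with inertial optimization methods and inertial PDEs in view. Their construction prolongs geodesics. Accordingly, their existence theorem asks for a locally compact space in which all short geodesics extend to a uniform length, and for an energy with Lipschitz derivative along geodesics. This excludes a square, a cone and the Wasserstein space. The last of these is reached in \cite{FKS2} by a lift to a Hilbert space. Friction, and with it the application to optimization, is left open in \cite{FKS}.

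On singular spaces, earlier work concerns motion without forces. Perelman and Petrunin \cite{PP,Pet} proved that an infinite \emph{quasigeodesic} starts in every direction of a finite-dimensional Alexandrov space. In the absence of boundary, almost every direction even starts an infinite geodesic \cite{KLP,BMS}. Nonsmooth forces were treated in Euclidean space by Schatzman \cite{Sch}, who constructed energy-conserving solutions of \eqref{eq:newton} for convex $E$.

In optimization, inertia improves the convergence rate from $1/n$ to $1/n^2$ \cite{Nes,Gul,BT}. The Riemannian versions in \cite{ZS,KY,MP} use both an upper and a lower curvature bound, and negative curvature is a true obstruction \cite{CB}. The Wasserstein space has no upper curvature bound. There, accelerated rates were derived for sufficiently regular solutions in continuous time \cite{WL,CLTW}, and a partial acceleration of gradient descent was obtained by step-size schedules \cite{PRSB}. We are not aware of an accelerated rate for a scheme made of JKO steps.

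The present paper treats both questions assuming only a lower curvature bound on the space. We keep the three-pillar plan of \cite{FKS} and replace each pillar. Write $D_p=\frac12d^2(\cdot,p)$, and suppose for this discussion that the curvature is nonnegative and that $E$ is convex.

\medskip
\textbf{Pillar 1: A class of curves that may bounce.} We consider Lipschitz curves along which all the functions $D_p$ are semiconcave. In finite dimension, they have one-sided velocities at every time, and their speeds converge whenever the curves do.

\medskip
\textbf{Pillar 2: A second-order evolution variational inequality.} In a Hilbert space, \eqref{eq:newton} and convexity give
\begin{equation}\label{eq:introEVI}
\frac{\mathrm d^2}{\mathrm dt^2}D_p(\gamma_t)\le|\gamma'|^2(t)+E(p)-E(\gamma_t)\qquad\text{for every }p.
\end{equation}
We take this inequality, together with the conservation of $\frac12|\gamma'|^2+E(\gamma)$, as the definition of Newtonian motion. On manifolds it is equivalent to \eqref{eq:newton}, and for $E=0$ it defines quasigeodesics.

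\medskip
\textbf{Pillar 3: A predictor that always exists.} In place of the point $x+\beta(x-x')$, we use any point $y$ such that
\begin{equation}\label{eq:intropred}
D_p(y)\le(1+\beta)D_p(x)-\beta D_p(x')+\tfrac12\beta(1+\beta)d^2(x,x')\qquad\text{for every }p.
\end{equation}
A complete geodesic space contains such points exactly when its curvature is nonnegative. The corrector is a step of the gradient flow or of the minimizing movement scheme.

\medskip
These tools give three results, which allow for any lower curvature bound.
\begin{enumerate}
\item \textbf{Existence} (Theorem~\ref{thm:main}). On every finite-dimensional Alexandrov space, and for every nonnegative, locally Lipschitz, semiconvex energy, a global energy-conserving Newtonian curve exists for every initial point and velocity.
\item \textbf{Failure in infinite dimension} (Theorem~\ref{thm:counter}). The first result, and with it the theorem of Perelman and Petrunin, is false in a compact convex subset of $\ell^2$. A relaxed existence theorem survives, and it covers lower semicontinuous energies (Proposition~\ref{prop:relaxed}).
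\item \textbf{Acceleration} (Theorem~\ref{thm:acc}). In any dimension, the scheme with friction converges at the rate $O(1/n^2)$. In nonnegative curvature, the constants are the Euclidean ones. Corollary~\ref{cor:W} is the case of the Wasserstein space.
\end{enumerate}
We make no claim of uniqueness, which fails already for a billiard at a corner.

Several ideas come from the construction of quasigeodesics in \cite{PP,Pet}. Our predictor is their radial curve, and we follow their strategy of building curves that may lose speed and restarting them before the loss accumulates. The volume argument in Lemma~\ref{lem:speed} is also modeled on theirs. Extrapolation in the Wasserstein space was studied in \cite{GNT}. The Lyapunov function of Section~\ref{sec:acc} is the classical one \cite{Nes,BT}, expanded so that it contains only distances, and the curvature-dependent friction appears in continuous time in \cite{AOBL}.

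\subsection*{General notations}
\renewcommand{\theequation}{N.\arabic{equation}}\setcounter{equation}{0}
Throughout, $(X,d)$ is a complete geodesic space with curvature $\ge-\kappa$ in the sense of Alexandrov, where $\kappa\ge0$. We set
\[
\zeta(r)=\sqrt\kappa\,r\coth(\sqrt\kappa\,r),\qquad\text{so that}\quad 1\le\zeta(r)\le1+\kappa r^2/3,
\]
with $\zeta\equiv1$ if $\kappa=0$. This function is nondecreasing.

The tangent cone at $x$ is $T_x$. Its distance is again denoted by $d$, and $\ip uw=\frac12(|u|^2+|w|^2-d^2(u,w))$. The vector $\log_xp\in T_x$ is the initial velocity of any minimizing geodesic $[0,1]\to X$ from $x$ to $p$. For a curve, $|\gamma'|$ is the metric speed and $\gamma^\pm(t)=\lim_{s\downarrow0}s^{-1}\log_{\gamma_t}\gamma_{t\pm s}$. One-sided derivatives of a real function are $f'_\pm$, and $f''$ is meant in distributions. Convexity refers to all minimizing geodesics.

We use the following standard facts \cite{AKP,BGP,PP,Pet}.
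\begin{enumerate}[label=(G\arabic*)]
\item Let $\tilde\angle(x;y,p)$ be the comparison angle at $x$, and let $M\ge\max\{d(x,p),d(y,p)\}$. Then
\begin{equation}\label{eq:hinge}
\ip{\log_xy}{\log_xp}\le d(x,y)d(x,p)\cos\tilde\angle(x;y,p)\le D_p(x)-D_p(y)+\tfrac12\zeta(M)d^2(x,y).
\end{equation}
The second inequality is Taylor's formula in the model plane.
\item A locally Lipschitz semiconcave function $f$ has a differential $d_xf$, which is Lipschitz on $T_x$. From every point starts a gradient curve $y_s$ of $f$, which can be continued as long as its length is finite. Its speed is at most the local Lipschitz constant of $f$, and
\[
(f\circ y)'_+=|y^+|^2,\qquad (D_p\circ y)'_+(s)\le-d_{y_s}f(\log_{y_s}p).
\]
\end{enumerate}
If $X$ has finite dimension $m\ge1$, then it is proper, each $T_x$ is an $m$-dimensional cone of nonnegative curvature, and the following hold.
\begin{enumerate}[label=(G\arabic*),resume]
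\item For any choice of geodesics, the maps $r^{-1}\log_x$ realize the pointed Gromov--Hausdorff convergence $(X,d/r,x)\to T_x$ as $r\downarrow0$. For $f$ as in (G2), $f(y)=f(x)+d_xf(\log_xy)+o(d(x,y))$. Moreover,
\[
d_xD_p(u)=-\max\ip u{\log_xp},
\]
the maximum being over the geodesics from $x$ to $p$. Consequently, if $d_xD_p(u)\le d_xD_p(w)$ for all $p$, then $\ip uz\ge\ip wz$ for all $z\in T_x$.
\item For a Lipschitz curve and almost every $t$, the vectors $\gamma^\pm(t)$ exist, are opposite, and have norm $|\gamma'|(t)$.
\item (Milka's lemma, \cite[Section 1.3]{Pet}.) For every $u\in T_x$ there is $w\in T_x$ with $|w|=|u|$ and $\ip uz+\ip wz\ge0$ for all $z\in T_x$.
\end{enumerate}
The known proof of (G5) uses quasigeodesics in the space of directions, so we do not claim an independent proof of the case $E=0$.

\renewcommand{\theequation}{\thesection.\arabic{equation}}

\section{First Pillar: Curves with Semiconcave Distance Functions}

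\begin{definition}[SC-curves]
A Lipschitz curve $\gamma$ is an \emph{SC-curve} if $(D_p\circ\gamma)''$ is bounded from above, uniformly for $p$ in bounded sets and on bounded time intervals.
\end{definition}

If semiconcave functions with a common constant converge uniformly, their derivatives converge almost everywhere. The next lemma turns this into convergence of speeds.

\begin{lemma}[Convergence of speeds]\label{lem:speed}
Let $X_j\to Y$ in the pointed Gromov--Hausdorff sense, where all the spaces have dimension $m$ and curvature $\ge-\kappa$. Let $P\subset Y$ be countable and dense, and for each $p\in P$ fix $p_j\in X_j$ with $p_j\to p$. Let $\gamma_j$ be piecewise Lipschitz curves in $X_j$, with uniformly bounded speeds, converging pointwise to a Lipschitz curve $\gamma$. If
\[
(D_{p_j}\circ\gamma_j)'\to(D_p\circ\gamma)'\quad\text{a.e., for every }p\in P,
\]
then $|\gamma_j'|\to|\gamma'|$ almost everywhere.
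\end{lemma}

\begin{proof}
Fix a time $t$ at which all these derivatives converge and (G4) applies to all the curves. Write $x_j=\gamma_j(t)$, $v_j=\gamma_j^+(t)$, $x=\gamma(t)$ and $v=\gamma^+(t)$. It suffices to show that every subsequence has a further one along which $|v_j|\to|v|$.

By Gromov's compactness theorem, we may assume that $(T_{x_j},v_j)\to(\mathcal T,v_\infty)$, where $\mathcal T$ is a nonnegatively curved cone of dimension at most $m$. For $p\in P$, choose $\log_{x_j}p_j$ attaining the maximum in (G3) for $u=v_j$. After a diagonal extraction, these vectors converge to some $w(p)\in\mathcal T$. For $p,q\in P\setminus\{x\}$ we have
\[
|w(p)|=d(x,p),\qquad \ip{v_\infty}{w(p)}=-d_xD_p(v),\qquad \angle(w(p),w(q))\ge\tilde\angle(x;p,q).
\]
Given $z\in T_x$, pick $p^i\in P$ with $i\log_xp^i\to z$. Let $\Psi z$ be the limit of $i\,w(p^i)$ along a fixed nonprincipal ultrafilter. By (G3), the map $\Psi\colon T_x\to\mathcal T$ satisfies
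\begin{equation}\label{eq:Psi}
|\Psi z|=|z|,\qquad\ip{\Psi z}{\Psi z'}\le\ip z{z'},\qquad\ip{v_\infty}{\Psi z}=\ip vz.
\end{equation}
In particular, $\Psi$ does not decrease distances.

Suppose that $v\ne0$. Then $v$ and $\bar v=\gamma^-(t)$ are opposite, and so are $\Psi v$ and $\Psi\bar v$. The splitting theorem gives $T_x=\R\times C_x$ and $\mathcal T=\R\times C$, with $v$ and $\Psi v$ on the positive axes. By \eqref{eq:Psi}, $\Psi(C_x)\subset C$ and $v_\infty=(|v|,u)$ for some $u\in C$. If $v=0$, put $C_x=T_x$, $C=\mathcal T$ and $u=v_\infty$. In both cases
\[
\Psi(C_x)\subset Z:=\{z\in C:\ip uz=0\},\qquad \dim C\le\dim C_x=:l.
\]
We must show that $u=0$. Otherwise $l\ge1$, and the Lipschitz function $\ip u\cdot$ grows at a positive linear rate along a geodesic from any $z\in Z$ to $u$. Thus $Z$ is porous, and $\mathcal H^l(Z)=0$. But $\Psi^{-1}$ is a $1$-Lipschitz map from a subset of $Z$ onto $C_x$, and $\mathcal H^l(C_x)>0$. This is a contradiction.
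\end{proof}

\begin{lemma}[One-sided velocities]\label{lem:onesided}
Let $X$ be finite-dimensional and let $\gamma\colon[a,b]\to X$ be an SC-curve. Then $\gamma^+(t)$ exists for every $t<b$ and $\gamma^-(t)$ exists for every $t>a$. If $|\gamma'|$ has an essential limit $\sigma$ at $t$ from the right, respectively from the left, then $|\gamma^\pm(t)|=\sigma$.
\end{lemma}

\begin{proof}
By symmetry, we consider only $\gamma^+$. Put $x=\gamma_t$. The vectors $s^{-1}\log_x\gamma_{t+s}$ are bounded. By (G3), every limit point $u$ satisfies $d_xD_p(u)=(D_p\circ\gamma)'_+(t)$ for all $p$, and this determines $u$.

The curves $\gamma_j(s)=\gamma_{t+s/j}$ in $(X,jd,x)$ converge to the ray $s\mapsto su$ in $T_x$. The rescaling preserves the upper bound on $(D_p\circ\gamma)''$. Hence Lemma~\ref{lem:speed} applies, and $|\gamma_j'|\to|u|$ almost everywhere. Therefore $\sigma=|u|$.
\end{proof}

\section{Second Pillar: A Second-Order Evolution Variational Inequality}

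Let $E\colon X\to[0,+\infty]$ be lower semicontinuous, and let $\lambda\in\R$. A \emph{datum} is a pair $(x,v)$ with $E(x)<\infty$ and $v\in T_x$. Its energy is $H_0=E(x)+\frac12|v|^2$.

\begin{definition}[Newtonian curves]\label{def:newton}
A \emph{relaxed Newtonian curve} with datum $(x,v)$ is a Lipschitz curve $\gamma\colon[0,T)\to X$ with $\gamma_0=x$, together with a nonincreasing function $H\le H_0$, such that:
\begin{enumerate}
\item $K:=H-E\circ\gamma\ge\frac12|\gamma'|^2$ almost everywhere;
\item for every $p$ with $E(p)<\infty$, we have $(D_p\circ\gamma)'_+(0)\le d_xD_p(v)$ and
\begin{equation}\label{eq:EVI}
(D_p\circ\gamma)''\le F_p:=2K\,\zeta(d(\gamma,p))+E(p)-E(\gamma)-\lambda D_p(\gamma).
\end{equation}
\end{enumerate}
The curve is \emph{dissipative} if $K=\frac12|\gamma'|^2$ almost everywhere. It is \emph{conservative} if, in addition, $H\equiv H_0$.
\end{definition}

The speed of such a curve is at most $\sqrt{2H_0}$. Given \eqref{eq:EVI}, the initial condition is equivalent to
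\begin{equation}\label{eq:int}
D_p(\gamma_t)\le D_p(x)+t\,d_xD_p(v)+\int_0^t(t-r)F_p(r)\dd r\qquad\text{for all }t.
\end{equation}
Our existence theorem holds under the following assumption, which makes every relaxed curve an SC-curve.

\begin{assumption}\label{ass}
$X$ is finite-dimensional, and $E\colon X\to[0,\infty)$ is locally Lipschitz and $\lambda$-convex.
\end{assumption}

We first check the definition in the smooth case.

\begin{proposition}
Let $X$ be a complete Riemannian manifold without boundary, and let $E\in C^1$ satisfy Assumption~\ref{ass}. Then the dissipative Newtonian curves are exactly the solutions of $\nabla_{\dot\gamma}\dot\gamma=-\nabla E(\gamma)$, and they are conservative.
\end{proposition}

\begin{proof}
Let $\gamma$ be dissipative. Suitable functions $D_{p_1},\dots,D_{p_m}$ form a local chart, so $\dot\gamma$ has locally bounded variation. Let $a$ be the measure $\nabla_{\dot\gamma}\dot\gamma$. For $p$ near the curve,
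\[
(D_p\circ\gamma)''=\big(|\dot\gamma|^2+O(d^2(\gamma,p))\big)\dd t-\ip a{\log_\gamma p}.
\]
Apply \eqref{eq:EVI} to a countable dense set of points $p$. The singular part of $a$ has nonnegative product with every direction, so it vanishes. The density of $a$ satisfies $-\ip a{\log_\gamma p}\le E(p)-E(\gamma)+O(d^2(\gamma,p))$. Letting $p\to\gamma_t$ gives $a=-\nabla E(\gamma)$.

Conversely, a solution conserves energy. At each time, \eqref{eq:hinge} bounds the upper second derivative of $D_p\circ\gamma$ by $\zeta(d(\gamma,p))|\dot\gamma|^2+\ip{\nabla E}{\log_\gamma p}$. This is at most $F_p$, by $\lambda$-convexity.
\end{proof}

\begin{remark}
On manifolds with bounded curvature and for $C^2$ energies, Definition~\ref{def:newton} therefore agrees with the notion in \cite[Section 2]{FKS}. For $\kappa=\lambda=0$ and $E=0$, conservative curves of unit speed are the quasigeodesics of \cite{PP}. Convex obstacles are included by taking $X$ to be the admissible region.
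\end{remark}

\begin{lemma}\label{lem:initial}
Under Assumption~\ref{ass}, a relaxed curve with datum $(x,v)$ satisfies $\gamma^+(0)=v$.
\end{lemma}

\begin{proof}
The vector $u=\gamma^+(0)$ exists by Lemma~\ref{lem:onesided}. Since $K\le H_0-E(\gamma)$ and $E$ is continuous, $|u|\le|v|$. The initial condition and (G3) give $\ip uv\ge|v|^2$. Hence $d(u,v)=0$.
\end{proof}

The next estimate is the core of the existence proof. Along some sequence of small times, the loss of energy is negligible compared with the bending of the curve, as seen from countably many fixed points.

\begin{proposition}[Loss of energy]\label{prop:loss}
Under Assumption~\ref{ass}, let $(\gamma,H)$ be a relaxed curve with datum $(x,v)$, and let $P\subset X$ be dense. Let $\Phi(t)\ge t$, and suppose that for each $p\in P$ there is $C_p$ such that, for small $t$,
\begin{equation}\label{eq:bend}
D_p(\gamma_t)\ge D_p(x)+t\,d_xD_p(v)-C_p\,t\,\Phi(t).
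\end{equation}
Then $\displaystyle\liminf_{t\downarrow0}\frac{H_0-H(t)}{\Phi(t)}=0$.
\end{proposition}

\begin{proof}
Choose $w_t=t^{-1}\log_x\gamma_t$, and put
\[
\Lambda(t)=H_0-H(t),\qquad A(t)=d(v,w_t),\qquad\delta(t)=(|v|-|w_t|)^+,\qquad e(t)=E(\gamma_t).
\]
By Lemma~\ref{lem:initial}, $A(t)\to0$. Constants below may depend on $x$, $v$ and $\gamma$. We prove three claims for small $t$:
\begin{enumerate}[label=(\arabic*)]
\item $\Lambda(t)\le2A(2t)^2+o(t)$;
\item $\delta(t)\le C\big(A(2t)^2+t\big)$;
\item $A(t)\le C\big(\Phi(t)+\delta(t)\big)$.
\end{enumerate}

For the first two, we test the inequality with a point of the curve itself. Let $0<t\le s$, and take $p=\gamma_s$ in \eqref{eq:int}. We have $d_xD_p(v)\le-s\ip v{w_s}$ and $2K(r)=|v|^2-2\Lambda(r)+2e(0)-2e(r)$. For $r\le s$, also $\zeta(d(\gamma_r,p))=1+O(s^2)$ and $D_p(\gamma_r)=O(s^2)$. Hence
\begin{equation}\label{eq:self}
\tfrac12d^2(\gamma_t,\gamma_s)\le\tfrac12d^2(tv,sw_s)+\int_0^t(t-r)\big[2e(0)+e(s)-3e(r)-2\Lambda(r)\big]\dd r+O(t^2s^2).
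\end{equation}

\textbf{Proof of Claim (1).} Take $s=t$. By (G3), $e(r)=e(0)+cr+o(r)$ with $c=d_xE(v)$. Since $\int_0^t(t-r)(t-3r)\dd r=0$, the terms containing $e$ contribute $o(t^3)$. As $\Lambda$ is nonnegative and nondecreasing,
\[
\tfrac14t^2\Lambda(t/2)\le2\int_0^t(t-r)\Lambda(r)\dd r\le\tfrac12t^2A(t)^2+o(t^3).
\]

\textbf{Proof of Claim (2).} We may assume that $v\ne0$. Take $s=2t$. In a cone, $2(|v||w_s|-\ip v{w_s})\le A(s)^2$. Thus \eqref{eq:self} gives
\[
t^{-2}d^2(\gamma_t,\gamma_s)\le d^2(v,2w_s)+Ct\le(2|w_s|-|v|)^2+2A(s)^2+Ct.
\]
Since $2|w_s|-|v|\to|v|>0$, it follows that
\[
t^{-1}d(\gamma_t,\gamma_s)\le2|w_s|-|v|+C\big(A(s)^2+t\big).
\]
By the triangle inequality, the left-hand side is at least $2|w_s|-|w_t|$. The claim follows.

\textbf{Proof of Claim (3).} For $p\in P$, choose $z=\log_xp$ with $d_xD_p(v)=-\ip vz$. Combining \eqref{eq:bend} with \eqref{eq:hinge}, we find $\ip{w_t}z\le\ip vz+C_z\Phi(t)$. The same holds for positive multiples of $z$, and by (G3) these multiples form a dense subset of $T_x$. For $z$ in this subset,
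\begin{equation}\label{eq:far}
d^2(w_t,z)\ge d^2(v,z)-2|v|\delta(t)-2C_z\Phi(t).
\end{equation}
Suppose that $A/(\Phi+\delta)\to\infty$ along a sequence $t_j\downarrow0$. The space of directions of $T_x$ at $v$ is compact, so we may assume that the directions from $v$ to $w_{t_j}$ converge to some $\xi$. There is a nonempty open set of points $z\ne v$ such that all geodesics from $v$ to $z$ make an angle less than $\pi/3$ with $\xi$. Choose $z$ in this open set and in the dense subset. For large $j$, comparison in $T_x$ gives
\[
d^2(w_{t_j},z)\le d^2(v,z)-d(v,z)A(t_j)+A(t_j)^2.
\]
Since $A(t_j)\to0$, this contradicts \eqref{eq:far}.

\textbf{Conclusion.} Suppose that $\Lambda(t)\ge\varepsilon\Phi(t)$ for some $\varepsilon>0$ and all small $t$. Since $\Phi(t)\ge t$, the term $o(t)$ in Claim (1) can be absorbed, and
\begin{equation}\label{eq:lower}
t\le\Phi(t)\le4\varepsilon^{-1}A(2t)^2.
\end{equation}
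Claims (2) and (3) now give $A(t)\le CA(2t)^2$. Fix a small $t_1$ with $CA(t_1)\le1/2$. Then $CA(2^{-j}t_1)\le2^{-2^j}$ for all $j$, which contradicts \eqref{eq:lower}.
\end{proof}

\section{Third Pillar: A Predictor--Corrector Scheme without Extensions}

\begin{definition}[Predictions]
Let $x',x\in X$, $a=d(x,x')$ and $\beta\in[0,1]$. A point $y$ is a \emph{$\beta$-prediction} of $(x',x)$ if $d(y,x)\le\beta a$ and, for every $p\in X$,
\begin{equation}\label{eq:P}
D_p(y)\le(1+\beta)D_p(x)-\beta D_p(x')+\tfrac12\beta(1+\beta)\,\zeta\big(d(x,p)+a\big)\,a^2.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:pred}
Let $y_s$ be the gradient curve of $D_{x'}$ starting at $x$. Then $Y(\beta)=y_{\log(1+\beta)}$ is a $\beta$-prediction of $(x',x)$. The curve $Y$ is $a$-Lipschitz on $[0,1]$, and
\begin{equation}\label{eq:predder}
(D_p\circ Y)'_+\le D_p(x)-D_p(x')+\tfrac32\zeta\big(d(x,p)+a\big)a^2.
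\end{equation}
\end{lemma}

\begin{proof}
The speed of $y_s$ is at most $d(y_s,x')$. Hence $d(y_s,x')\le e^sa$, and $Y$ is $a$-Lipschitz. Write $\bar\zeta=\zeta(d(x,p)+a)$.

Along a geodesic from $y_s$ to $p$, the distance to $x'$ is at least the corresponding distance in the comparison triangle. Therefore
\[
-d_{y_s}D_{x'}(\log_{y_s}p)\le d(y_s,x')\,d(y_s,p)\cos\tilde\angle(y_s;x',p).
\]
By (G2) and \eqref{eq:hinge}, for $s\le\log2$,
\begin{equation}\label{eq:ode}
(D_p\circ y)'_+(s)\le D_p(y_s)-D_p(x')+\tfrac12\bar\zeta e^{2s}a^2.
\end{equation}
Multiplying by $e^{-s}$ and integrating gives \eqref{eq:P}. Inserting \eqref{eq:P} into \eqref{eq:ode} and dividing by $1+\beta$ gives \eqref{eq:predder}.
\end{proof}

\begin{remark}
The curvature assumption is necessary. Suppose that a geodesic space has $1$-predictions with $\zeta\equiv1$, and let $x$ be a midpoint of $x'$ and $q$. Taking $p=q$ in \eqref{eq:P} forces $y=q$. Then \eqref{eq:P} is the midpoint inequality that defines nonnegative curvature. This also shows that, for $\kappa=0$, our predictor is the one in \cite{FKS} whenever the geodesic extends.
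\end{remark}

\begin{definition}[Correctors]
Let $E\colon X\to(-\infty,+\infty]$ be proper, and let $h>0$ with $\lambda h\le1$. A map $S_h\colon X\to X$ is a \emph{corrector of step $h$} if, for all $y,p\in X$,
\begin{equation}\label{eq:C}
D_p(S_hy)+hE(S_hy)\le(1-\lambda h)D_p(y)+hE(p).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:corr}
The following maps are correctors.
\begin{enumerate}[label=(\alph*)]
\item The gradient flow of $-E$ at time $s$, if $E$ is locally Lipschitz, $\lambda$-convex and bounded below. Here $h=\int_0^se^{-\lambda r}\dd r$.
\item The proximal map $J_sy=\arg\min(sE+D_y)$, for $1+\lambda s>0$, with $h=s/(1+\lambda s)$. Here $E$ is lower semicontinuous, has dense domain and is bounded below by a quadratic function of the distance. Moreover, either $X$ is also $\mathrm{CAT}(0)$ and $E$ is $\lambda$-convex, or $X=(\Pp_2(\R^m),W_2)$ and $E$ is $\lambda$-convex along generalized geodesics.
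\end{enumerate}
\end{lemma}

\begin{proof}
(a) The flow $y_r$ is global, because $\int|y'|^2\le E(y_0)-\inf E$. By (G2) and $\lambda$-convexity, for $r\le s$,
\[
(D_p\circ y)'_+(r)+\lambda D_p(y_r)\le E(p)-E(y_r)\le E(p)-E(y_s).
\]
Multiply by $e^{\lambda(r-s)}$ and integrate.

(b) By \cite[Theorem 4.1.2 and Lemma 9.2.7]{AGS}, $J_s$ is well defined and
\begin{equation}\label{eq:prox}
(1+\lambda s)D_p(J_sy)+sE(J_sy)+D_y(J_sy)\le D_p(y)+sE(p).
\end{equation}
Drop the term $D_y(J_sy)$ and divide by $1+\lambda s$.
\end{proof}

\begin{definition}[Predictor--corrector scheme]\label{def:scheme}
Given $U_0$, $U_1$, a corrector $S_h$ and numbers $\beta_n\in[0,1]$, let $Y_n$ be a $\beta_n$-prediction of $(U_{n-1},U_n)$ and let $U_{n+1}=S_hY_n$. We write $a_n=d(U_n,U_{n-1})$.
\end{definition}

Frictionless motion with time step $\tau$ corresponds to $\beta_n=1$ and $h=\tau^2$.

\begin{proposition}[Discrete inequalities]\label{prop:discrete}
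Let $E\ge0$, $\beta_n=1$ and $h=\tau^2$. Put $K_n=a_n^2/(2\tau^2)$ and $H_n=K_n+E(U_n)$. For $n\ge1$ and every $p$,
\begin{gather}
H_{n+1}\le(1+|\lambda|\tau^2)H_n,\label{eq:dH}\\
\frac{D_p(U_{n+1})-2D_p(U_n)+D_p(U_{n-1})}{\tau^2}\le2K_n\zeta\big(d(U_n,p)+a_n\big)+E(p)-E(U_{n+1})-\lambda D_p(Y_n).\label{eq:dEVI}
\end{gather}
\end{proposition}

\begin{proof}
For \eqref{eq:dH}, take $p=U_n$ in \eqref{eq:C} and use $d(Y_n,U_n)\le a_n$. For \eqref{eq:dEVI}, add \eqref{eq:P} and \eqref{eq:C}.
\end{proof}

\section{Compactness Argument and Limiting Procedure}

We initialize the frictionless scheme with $U_0=x$ and a point $U_1$ such that
\begin{equation}\label{eq:prepared}
\tau^{-1}\log_xU_1\to v,\qquad E(U_1)\to E(x)\qquad\text{as }\tau\downarrow0.
\end{equation}
If $E$ is continuous, this is possible for every $v\in T_x$, since the velocities of geodesics are dense in $T_x$. The first limit passage works in any dimension.

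\begin{proposition}[Relaxed curves]\label{prop:relaxed}
Let $E\ge0$ be lower semicontinuous and admit correctors of all small steps. Assume that bounded subsets of its sublevel sets are relatively compact, and that \eqref{eq:prepared} holds. Then, along a sequence $\tau\downarrow0$, the curves $t\mapsto U_{\lceil t/\tau\rceil}$ converge locally uniformly to a relaxed Newtonian curve on $[0,\infty)$ with datum $(x,v)$.
\end{proposition}

\begin{proof}
We have $H_1\to H_0$. By \eqref{eq:dH}, $H_n\le H_0+o(1)$ on bounded time intervals. Thus $a_n=O(\tau)$, and the points $U_n$ stay in a compact set on each such interval. Put $n=\lceil t/\tau\rceil$. The Arzel\`a--Ascoli and Helly theorems give a sequence along which $U_n\to\gamma_t$ locally uniformly and $H_n\to H(t)$ for $t>0$. Here $\gamma$ is Lipschitz, and $H\le H_0$ is nonincreasing.

By lower semicontinuity, $\limsup K_n\le H(t)-E(\gamma_t)=K(t)$. Fatou's lemma gives $d(\gamma_s,\gamma_t)\le\int_s^t\sqrt{2K}$, so $\frac12|\gamma'|^2\le K$.

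The right-hand side of \eqref{eq:dEVI} is locally bounded, and its upper limit is at most $F_p(t)$. Testing against nonnegative smooth functions gives \eqref{eq:EVI}. Finally, semiconcavity and \eqref{eq:prepared} give $D_p(U_1)-D_p(U_0)\le\tau\,d_xD_p(v)+o(\tau)$. Summing \eqref{eq:dEVI} twice and passing to the limit gives \eqref{eq:int}.
\end{proof}

In finite dimension, the limit hides no kinetic energy.

\begin{proposition}[Dissipative curves]\label{prop:diss}
Under Assumption~\ref{ass}, every datum admits a dissipative Newtonian curve on $[0,\infty)$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:relaxed} with the predictor of Lemma~\ref{lem:pred} and the corrector of Lemma~\ref{lem:corr}(a). Since $E$ is continuous, $K_{\lceil t/\tau\rceil}\to K(t)$. We work on a bounded interval $[0,T]$.

For $n\ge1$ and $\beta\in[0,1)$, let $y^\tau((n+\beta)\tau)$ be the $\beta$-prediction of $(U_{n-1},U_n)$. On $[0,\tau)$, put $y^\tau=x$. These curves have bounded speeds and converge to $\gamma$. Since $E$ is locally Lipschitz, $d(Y_n,U_{n+1})=O(\tau^2)$. Hence the jumps of $y^\tau$ add up to $O(\tau)$.

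Fix $p$, and let $q^\tau=\tau^{-1}(D_p(U_n)-D_p(U_{n-1}))$ on $[n\tau,(n+1)\tau)$. By the discrete semiconcavity \eqref{eq:dEVI}, $q^\tau\to(D_p\circ\gamma)'$ in $L^1$. By \eqref{eq:predder},
\[
(D_p\circ y^\tau)'\le q^\tau+O(\tau)\quad\text{on }[\tau,T].
\]
The integrals of the two sides differ by $O(\tau)$, because the jumps are small. Therefore $(D_p\circ y^\tau)'\to(D_p\circ\gamma)'$ in $L^1$.

Along a subsequence, this convergence holds almost everywhere for all $p$ in a countable dense set. Lemma~\ref{lem:speed} then gives
\[
\int_0^T|\gamma'|=\lim\int_0^T|(y^\tau)'|\ge\lim\sum_{n\le T/\tau}a_n=\int_0^T\sqrt{2K}.
\]
Since $|\gamma'|\le\sqrt{2K}$, equality holds almost everywhere.
\end{proof}

The limit of the scheme may lose energy, for instance when it hits the boundary. We remove this loss by restarting the curve with an elastic bounce.

\begin{proposition}[Almost conservative curves]\label{prop:almost}
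Under Assumption~\ref{ass}, for every datum and all $T,\varepsilon>0$ there is a dissipative curve on $[0,T)$ with $H\ge H_0-\varepsilon(2T+2)$.
\end{proposition}

\begin{proof}
Let $P=\{p_1,p_2,\dots\}$ be dense. All relaxed curves with the given datum, defined on intervals $[0,b)$ with $b\le T$, have speed at most $\sqrt{2H_0}$ and stay in a fixed ball. Hence there are constants $c_i>0$ which bound $F_{p_i}$ and $|(D_{p_i}\circ\gamma)'|$ for all of them. To such a curve we associate the nonnegative measures
\[
\nu_i=c_i\dd t-(D_{p_i}\circ\gamma)'',\qquad\mu=\dd t+\sum_{i\ge1}2^{-i}c_i^{-1}\nu_i\qquad\text{on }(0,b).
\]
The mass of $\nu_i$ is at most $c_i(T+2)$, so the mass of $\mu$ is at most $2T+2$.

Consider the dissipative curves on intervals $[0,b)$, $b\le T$, with the given datum and with
\begin{equation}\label{eq:budget}
H_0-H(b^-)\le\varepsilon\,\mu((0,b)).
\end{equation}
We include the empty curve, with $b=0$ and $H(0^-)=H_0$. Order this family by extension. The union of a chain again satisfies \eqref{eq:budget}, so Zorn's lemma gives a maximal element $(\gamma,H)$. It suffices to show that $b=T$.

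Suppose that $b<T$. If $b=0$, put $\gamma_b=x$ and $w=v$. Otherwise, extend $\gamma$ continuously to $b$. By Lemma~\ref{lem:onesided}, $u=\gamma^-(b)$ exists and
\[
\tfrac12|u|^2=H(b^-)-E(\gamma_b).
\]
Let $w$ be given by (G5). The datum $(\gamma_b,w)$ has energy $H(b^-)$, and (G3) gives
\[
d_{\gamma_b}D_p(w)\le-d_{\gamma_b}D_p(u)=(D_p\circ\gamma)'_-(b)\qquad\text{for every }p.
\]
Continue $\gamma$ on $[b,T)$ by a dissipative curve with datum $(\gamma_b,w)$, which exists by Proposition~\ref{prop:diss}. Neither $H$ nor $(D_p\circ\gamma)'$ jumps upward at $b$. Thus the concatenation is dissipative.

By Lemma~\ref{lem:initial}, $(D_{p_i}\circ\gamma)'_+(b)=d_{\gamma_b}D_{p_i}(w)$. Therefore
\[
D_{p_i}(\gamma_{b+t})\ge D_{p_i}(\gamma_b)+t\,d_{\gamma_b}D_{p_i}(w)-t\,\nu_i((b,b+t)).
\]
So Proposition~\ref{prop:loss} applies to the new piece, with $\Phi(t)=\mu((b,b+t))$. It gives $t\in(0,T-b)$ with
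\[
H(b^-)-H(b+t)\le\varepsilon\,\mu((b,b+t)).
\]
Then \eqref{eq:budget} holds on $[0,b+t)$, which contradicts maximality.
\end{proof}

\begin{theorem}[Existence of Newtonian motion]\label{thm:main}
Let $X$ be a finite-dimensional Alexandrov space with curvature $\ge-\kappa$, possibly with boundary. Let $E\colon X\to[0,\infty)$ be locally Lipschitz and $\lambda$-convex. For every $x\in X$ and $v\in T_x$, there is a conservative Newtonian curve $\gamma\colon[0,\infty)\to X$ with $\gamma_0=x$ and $\gamma^+(0)=v$. Its one-sided velocities exist at every $t>0$, and
\[
\tfrac12|\gamma^\pm(t)|^2+E(\gamma_t)=\tfrac12|v|^2+E(x).
\]
\end{theorem}

\begin{proof}
Proposition~\ref{prop:almost} gives dissipative curves $(\gamma^j,H^j)$ on $[0,j)$ with $H_0-1/j\le H^j\le H_0$. A subsequence converges locally uniformly to a curve $\gamma$. The inequalities \eqref{eq:EVI} and \eqref{eq:int} pass to the limit, with $K=H_0-E\circ\gamma$. The functions $D_p\circ\gamma^j$ are locally uniformly semiconcave, so Lemma~\ref{lem:speed} gives
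\[
\tfrac12|\gamma'|^2=\lim\tfrac12|(\gamma^j)'|^2=\lim\big(H^j-E\circ\gamma^j\big)=K\qquad\text{almost everywhere.}
\]
Thus $\gamma$ is conservative. The remaining statements follow from Lemmas~\ref{lem:initial} and~\ref{lem:onesided}.
\end{proof}

Finite dimension cannot be weakened to compactness. We prove the following in Appendix~\ref{app}.

\begin{theorem}\label{thm:counter}
There are a compact convex set $X\subset\ell^2$ and a unit-speed segment in $X$, with initial point $x$ and velocity $v$, such that for $E=0$ and $\kappa=\lambda=0$ no conservative curve with datum $(x,v)$ exists on $[0,T)$ for any $T>1$. In other words, no quasigeodesic of length greater than $1$ starts in the direction $v$.
\end{theorem}

\section{Nesterov acceleration as Newtonian motion with friction}\label{sec:acc}

Taking $\beta_n<1$ in Definition~\ref{def:scheme} introduces friction. In this section we need neither compactness nor finite dimension.

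\begin{theorem}[Acceleration]\label{thm:acc}
Let $X$ be a complete geodesic space with curvature $\ge-\kappa$. Let $E$ have a minimizer $x_*$, and let $S_h$ be a corrector with $\lambda\ge0$. Run the scheme from $U_0$ and $U_1=S_hU_0$.
\begin{enumerate}[label=(\alph*)]
\item Let $R\ge d(U_0,x_*)$, $\bar\zeta=\zeta(3R)$ and $\beta_n=\dfrac{n-1}{n+2\bar\zeta}$. Then, for $n\ge1$, we have $d(U_n,x_*)\le d(U_0,x_*)$ and
\[
E(U_n)-\min E\le\frac{2\bar\zeta\,d^2(U_0,x_*)}{h\,(n+1)(n+2\bar\zeta-1)}.
\]
If $\kappa=0$, then $\bar\zeta=1$, and the bound is $2d^2(U_0,x_*)/(h(n+1)^2)$.
\item Let $\kappa=0$, $\lambda>0$, $E(U_0)<\infty$, $\theta=\sqrt{\lambda h}$ and $\beta_n=\dfrac{1-\theta}{1+\theta}$. Then
\[
E(U_n)-\min E\le(1-\theta)^n\Big(E(U_0)-\min E+\tfrac\lambda2d^2(U_0,x_*)\Big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\Delta_n=h(E(U_n)-\min E)$, $r_n=D_{x_*}(U_n)$ and $k_n=\frac12a_n^2$. Suppose that $\zeta(d(U_n,x_*)+a_n)\le\bar\zeta$, where $\bar\zeta=1$ in part (b). Apply \eqref{eq:C} with $p=U_n$ and with $p=x_*$, and then use the two properties of a prediction. With $\beta=\beta_n$, this gives
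\begin{align}
\Delta_{n+1}+k_{n+1}&\le\Delta_n+(1-\lambda h)\beta^2k_n,\label{eq:a1}\\
\Delta_{n+1}+r_{n+1}&\le(1-\lambda h)\big[(1+\beta)r_n-\beta r_{n-1}+\bar\zeta\beta(1+\beta)k_n\big].\label{eq:a2}
\end{align}
The bracket is nonnegative by \eqref{eq:P}. The triangle and Cauchy--Schwarz inequalities also give, for $t\ge1$,
\begin{equation}\label{eq:pos}
(t-1)r_{n-1}\le t\,r_n+t(t-1)k_n.
\end{equation}

(a) Put $t_n=1+\frac{n-1}{2\bar\zeta}$ and $A_n=\bar\zeta t_n(t_n-1)$. Then $t_{n+1}\beta_n=t_n-1$, and
\[
A_{n+1}\beta_n^2+\bar\zeta t_{n+1}\beta_n(1+\beta_n)=A_n,\qquad A_{n+1}-A_n=\tfrac12(t_{n+1}+t_n-1)\le t_n.
\]
Define
\[
L_n=(A_n+t_n)\Delta_n+A_nk_n+t_nr_n-(t_n-1)r_{n-1}.
\]
By \eqref{eq:C}, $L_1=\Delta_1+r_1\le r_0$. Assume inductively that $L_n\le r_0$ and $r_{n-1},r_n\le r_0$. Then $d(U_n,x_*)+a_n\le3R$, so \eqref{eq:a1} and \eqref{eq:a2} hold. Replace the factor $1-\lambda h$ by $1$ in both. Multiply the first by $A_{n+1}$ and the second by $t_{n+1}$, add them, and subtract $(t_{n+1}-1)r_n$. We obtain
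\[
L_{n+1}\le A_{n+1}\Delta_n+A_nk_n+t_nr_n-(t_n-1)r_{n-1}\le L_n.
\]
In particular, $t_{n+1}r_{n+1}\le r_0+(t_{n+1}-1)r_n$. Hence $r_{n+1}\le r_0$, which closes the induction.

By \eqref{eq:pos}, $(A_n+t_n)\Delta_n\le L_n\le r_0$. It remains to note that $A_n+t_n=(n+1)(n+2\bar\zeta-1)/(4\bar\zeta)$.

(b) Put $U_{-1}=U_0$, so that \eqref{eq:a1} and \eqref{eq:a2} also hold for $n=0$. Define
\[
L_n=\Delta_n+\theta r_n+(1-\theta)k_n-\theta(1-\theta)r_{n-1}.
\]
By \eqref{eq:pos} with $t=1/\theta$, we have $L_n\ge\Delta_n$. Multiply \eqref{eq:a1} by $1-\theta$ and \eqref{eq:a2} by $\theta$, add them, and subtract $\theta(1-\theta)r_n$. Since $1-\lambda h=1-\theta^2$ and $(1+\theta)(1+\beta)=2$,
\[
L_{n+1}\le(1-\theta)\Big[\Delta_n+\theta r_n-\theta(1-\theta)r_{n-1}+(1-\theta)\frac{1+\theta^2}{1+\theta}k_n\Big]\le(1-\theta)L_n.
\]
Finally, $L_0=\Delta_0+\lambda hr_0$.
\end{proof}

\subsection{The Wasserstein space}

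The space $(\Pp_2(\R^m),W_2)$ is complete, geodesic and nonnegatively curved \cite[Chapter 7]{AGS}. It has an explicit predictor. Let $(Z',Z)$ be an optimal coupling of $(\mu',\mu)$, and let
\begin{equation}\label{eq:Wpred}
y=\operatorname{law}(Y),\qquad Y=Z+\beta(Z-Z').
\end{equation}
Clearly $W_2(y,\mu)\le\beta W_2(\mu,\mu')$. Given $p\in\Pp_2$, glue a random variable $Q$ with law $p$ so that $(Z,Q)$ is optimal. Then
\[
|Y-Q|^2=(1+\beta)|Z-Q|^2-\beta|Z'-Q|^2+\beta(1+\beta)|Z-Z'|^2.
\]
Taking expectations and using $\mathbb E|Z'-Q|^2\ge W_2^2(\mu',p)$ gives \eqref{eq:P}.

\begin{corollary}[Accelerated JKO and forward--backward schemes]\label{cor:W}
Use the predictor \eqref{eq:Wpred}, and let $\lambda\ge0$. Theorem~\ref{thm:acc} holds with $\kappa=0$ in each of the following cases, provided that $E$ has a minimizer.
\begin{enumerate}[label=(\alph*)]
\item $E$ is lower semicontinuous, has dense domain and is $\lambda$-convex along generalized geodesics. The corrector is the JKO step $J_s$, and $h=s/(1+\lambda s)$.
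\item $E(\mu)=\int V\dd\mu+\mathcal F(\mu)$, where $V$ is $\lambda$-convex with $L$-Lipschitz gradient and $\mathcal F$ is as in Lemma~\ref{lem:corr}(b) with $\lambda=0$. The corrector is $S_hy=J_h^{\mathcal F}\big((\mathrm{id}-h\nabla V)_\#y\big)$, with $h=1/L$.
\end{enumerate}
In particular, let $\pi\propto e^{-V}$ be a probability measure, with $V$ as in (b), and let $\mathcal F$ be the entropy. With the respective choices of $\beta_n$, the iterates satisfy
\begin{gather*}
\mathrm{KL}(\mu_n|\pi)\le\frac{2L\,W_2^2(\mu_0,\pi)}{(n+1)^2},\\
\mathrm{KL}(\mu_n|\pi)\le\Big(1-\sqrt{\lambda/L}\Big)^n\Big(\mathrm{KL}(\mu_0|\pi)+\tfrac\lambda2W_2^2(\mu_0,\pi)\Big).
\end{gather*}
\end{corollary}

\begin{proof}
Case (a) is Lemma~\ref{lem:corr}(b). In case (b), inequality \eqref{eq:C} is due to Salim, Korba and Luise \cite{SKL}. We include a proof that needs no absolute continuity.

Let $Y$ have law $y$. Put $g=\nabla V(Y)$, $\nu=\operatorname{law}(Y-hg)$, $\mu=J_h^{\mathcal F}\nu$ and $\mathcal V(\rho)=\int V\dd\rho$. Coupling $p$ optimally with $Y$ and using the $\lambda$-convexity of $V$, we get
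\[
D_p(\nu)\le(1-\lambda h)D_p(y)+h\big(\mathcal V(p)-\mathcal V(y)\big)+\tfrac{h^2}2\mathbb E|g|^2.
\]
For every $z\in\R^m$, smoothness gives $hV(z)\le hV(Y)+\frac12|z-Y+hg|^2-\frac{h^2}2|g|^2$. Coupling $\mu$ optimally with $Y-hg$, we get
\[
h\mathcal V(\mu)\le h\mathcal V(y)+D_\nu(\mu)-\tfrac{h^2}2\mathbb E|g|^2.
\]
Finally, \eqref{eq:prox} reads $D_p(\mu)+h\mathcal F(\mu)+D_\nu(\mu)\le D_p(\nu)+h\mathcal F(p)$. The sum of these three inequalities is \eqref{eq:C}.
\end{proof}

\begin{remark}
These rates count steps of the scheme. Each prediction requires an optimal coupling of two consecutive iterates, and we make no claim about the cost of computing it.
\end{remark}

\subsection{Manifolds of nonnegative curvature}

\begin{corollary}
Let $X$ be a complete Riemannian manifold with nonnegative sectional curvature. Let $E\in C^1$ have a minimizer and be $\lambda$-convex, $\lambda\ge0$, with $L$-Lipschitz gradient. Then Theorem~\ref{thm:acc} holds, with $\kappa=0$ and $h=1/L$, for Nesterov's method
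\[
Y_n=\exp_{U_n}\big(-\beta_n\log_{U_n}U_{n-1}\big),\qquad U_{n+1}=\exp_{Y_n}\big(-h\nabla E(Y_n)\big).
\]
\end{corollary}

\begin{proof}
Toponogov's theorem gives $D_p(\exp_xu)\le D_p(x)-\ip u{\log_xp}+\frac12|u|^2$ for all $u\in T_x$. Taking $u=-\beta\log_xx'$ and using \eqref{eq:hinge} gives \eqref{eq:P}. Taking $x=y$ and $u=-h\nabla E(y)$ gives \eqref{eq:C}, by $\lambda$-convexity and the descent inequality $E(S_hy)\le E(y)-\frac h2|\nabla E(y)|^2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem[AKP24]{AKP} S. Alexander, V. Kapovitch, A. Petrunin, \emph{Alexandrov Geometry: Foundations}, Grad. Stud. Math. 236, AMS, 2024.
\bibitem[AOBL20]{AOBL} F. Alimisis, A. Orvieto, G. B\'ecigneul, A. Lucchi, A continuous-time perspective for modeling acceleration in Riemannian optimization, \emph{AISTATS}, 2020.
\bibitem[AGS08]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
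\bibitem[BT09]{BT} A. Beck, M. Teboulle, A fast iterative shrinkage-thresholding algorithm for linear inverse problems, \emph{SIAM J. Imaging Sci.} 2 (2009).
\bibitem[BMS23]{BMS} E. Bru\`e, A. Mondino, D. Semola, The metric measure boundary of spaces with Ricci curvature bounded below, arXiv:2205.10609.
\bibitem[BGP92]{BGP} Yu. Burago, M. Gromov, G. Perelman, A.\,D. Alexandrov spaces with curvature bounded below, \emph{Russian Math. Surveys} 47 (1992).
\bibitem[CLTW25]{CLTW} S. Chen, Q. Li, O. Tse, S.\,J. Wright, Accelerating optimization over the space of probability measures, \emph{J. Mach. Learn. Res.} 26 (2025).
\bibitem[CB22]{CB} C. Criscitiello, N. Boumal, Negative curvature obstructs acceleration for strongly geodesically convex optimization, even with exact first-order oracles, \emph{COLT}, 2022.
\bibitem[FKS26a]{FKS} M. Fornasier, J. Klemenc, A. Scagliotti, Newtonian dynamics in metric spaces, arXiv:2611.03443.
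\bibitem[FKS26b]{FKS2} M. Fornasier, J. Klemenc, A. Scagliotti, A Lions lift framework for gradient and Newtonian evolutions in Wasserstein spaces, arXiv:2611.24761.
\bibitem[GNT24]{GNT} T. Gallou\"et, A. Natale, G. Todeschi, From geodesic extrapolation to a variational BDF2 scheme for Wasserstein gradient flows, \emph{Math. Comp.} 93 (2024).
\bibitem[G\"ul92]{Gul} O. G\"uler, New proximal point algorithms for convex minimization, \emph{SIAM J. Optim.} 2 (1992).
\bibitem[KLP21]{KLP} V. Kapovitch, A. Lytchak, A. Petrunin, Metric-measure boundary and geodesic flow on Alexandrov spaces, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem[KY22]{KY} J. Kim, I. Yang, Accelerated gradient methods for geodesically convex optimization: tractable algorithms and convergence analysis, \emph{ICML}, 2022.
\bibitem[MP23]{MP} D. Mart\'inez-Rubio, S. Pokutta, Accelerated Riemannian optimization: handling constraints with a prox to bound geometric penalties, \emph{COLT}, 2023.
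\bibitem[Nes83]{Nes} Yu. Nesterov, A method of solving a convex programming problem with convergence rate $O(1/k^2)$, \emph{Soviet Math. Dokl.} 27 (1983).
\bibitem[PRSB25]{PRSB} J. Park, A. Roy, J.\,W. Siegel, A. Bhattacharya, Acceleration via silver step-size on Riemannian manifolds with applications to Wasserstein space, 2025.
\bibitem[PP95]{PP} G. Perelman, A. Petrunin, Quasigeodesics and gradient curves in Alexandrov spaces, preprint, 1995.
\bibitem[Pet07]{Pet} A. Petrunin, Semiconcave functions in Alexandrov's geometry, \emph{Surveys in Differential Geometry} XI (2007).
\bibitem[SKL20]{SKL} A. Salim, A. Korba, G. Luise, The Wasserstein proximal gradient algorithm, \emph{NeurIPS}, 2020.
\bibitem[Sch78]{Sch} M. Schatzman, A class of nonlinear differential equations of second order in time, \emph{Nonlinear Anal.} 2 (1978).
\bibitem[WL22]{WL} Y. Wang, W. Li, Accelerated information gradient flow, \emph{J. Sci. Comput.} 90 (2022).
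\bibitem[ZS18]{ZS} H. Zhang, S. Sra, An estimate sequence for geodesically convex optimization, \emph{COLT}, 2018.
\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:counter}}\label{app}

We build a billiard in which successive reflections pass kinetic energy to higher and higher coordinates, from which it cannot return.

\medskip
\textbf{Step 1: The set.} Let $e_0,e_1,\dots$ be the standard basis of $\ell^2$, with coordinates $z^0,z^1,\dots$. For $n\ge1$, put
\[
\alpha_n=\tfrac12-2^{-n-1},\qquad b_n=\sqrt{1-\alpha_n^2},\qquad v_n=\alpha_ne_0+b_ne_n,\qquad\delta_n=4^{-n-3}.
\]
Let $t_n=1-2^{-n}$ for $n\ge0$. Define $\gamma\colon[0,1]\to\ell^2$ by $\gamma_0=0$ and $\dot\gamma=v_n$ on $(t_{n-1},t_n)$. Its coordinate $\gamma^0$ increases from $0$ to $1/3$. Define the affine functions
\[
g_n(z)=\ip{v_n-v_{n+1}}{z-\gamma_{t_n}}=b_n(z^n-b_n2^{-n})-b_{n+1}z^{n+1}-2^{-n-2}(z^0-\gamma^0_{t_n}).
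\]
Let
\[
B=\{|z^0|\le1,\ -\delta_n\le z^n\le b_n2^{-n}+\delta_n\ \ \forall n\ge1\},\qquad X=\{z\in B:g_n(z)\le0\ \ \forall n\ge1\}.
\]
The set $X$ is compact and convex, so it has nonnegative curvature. We record three properties.
\begin{enumerate}[label=(\roman*)]
\item If $z\in B$ and $z^n=0$, then $g_n(z)\le-\frac342^{-n}+\delta_{n+1}+\frac132^{-n}<0$.
\item If $z\in B$ and $z^0\ge1/3$, then $g_n(z)\le\delta_n+\delta_{n+1}-4^{-n-2}<0$.
\item $g_n(\gamma_t)<0$ for $t\ne t_n$, and $g_n(\gamma_1)\le-\frac382^{-n}$.
\end{enumerate}
For (ii), we used $\frac13-\gamma^0_{t_n}\ge2^{-n-2}$. For (iii), property (i) covers $t\le t_{n-1}$. The slope of $g_n\circ\gamma$ is $1-\alpha_n\alpha_{n+1}\ge\frac34$ on $(t_{n-1},t_n)$, the opposite of this on $(t_n,t_{n+1})$, and negative afterwards.

Thus $\gamma$ lies in $X$ and satisfies the constraints defining $B$ strictly. It is reflected specularly by the hyperplane $\{g_n=0\}$ at time $t_n$. By (iii), the point $\gamma_1-e_0$ also belongs to $X$.

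Let $\eta$ be a conservative curve with datum $(0,v_1)$ on $[0,T)$, where $T>1$. So $\eta$ has unit speed and $(D_p\circ\eta)''\le1$ for all $p\in X$. We derive a contradiction.

\medskip
\textbf{Step 2: Free directions.} If $\eta_t+e\in X$ for all $t$ in an open interval, then $f=\ip\eta e$ is convex there. Indeed, the second difference of $D_{\eta_t+e}\circ\eta$ at $t$ gives
\[
f(t+r)-2f(t)+f(t-r)\ge\tfrac12|\eta_{t+r}-\eta_t|^2+\tfrac12|\eta_{t-r}-\eta_t|^2-r^2.
\]
The right-hand side is always at least $-r^2$, so $f$ is semiconvex. It is $o(r^2)$ for almost every $t$, so $f''\ge0$.

In particular, for $j\ge1$, the coordinate $\eta^j$ is affine as long as the finitely many constraints involving $z^j$ hold strictly.

\medskip
\textbf{Step 3: $\eta=\gamma$ on $[0,1]$.} For $t\le t_1$, inequality \eqref{eq:int} with $p=tv_1$ gives $\eta_t=\gamma_t$. Suppose now that $\eta=\gamma$ on $[0,t]$, with $t_1\le t\le t_n$. By (iii), $g_{n+1}(\eta)<0$ on $[0,t+r]$ for some $r>0$.

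We claim that, for every $j\ge n+2$, we have $\eta^j=0$ and $g_j(\eta)<0$ on $[0,t+r]$. By induction, $g_{j-1}(\eta)<0$ on this interval. By (i), all the constraints involving $z^j$ are then strict whenever $\eta^j=0$. Since $\eta^j$ vanishes initially, Step 2 shows that it keeps vanishing, and the claim follows.

On $[0,t+r]$, the curve $\eta$ therefore lies in $X\cap\operatorname{span}(e_0,\dots,e_{n+1})$, which is a polytope by (i). At most one of its constraints is active at $\gamma_t$. If none is, $\eta$ is affine near $t$ by Step 2. If one is, the components of $\eta$ parallel to that facet are affine near $t$. The outer normal component is concave and is maximal at $t$. Its derivative has constant modulus, because $\eta$ has unit speed. So the reflection is specular. In both cases $\eta=\gamma$ beyond $t$. By continuity, $\eta=\gamma$ on $[0,1]$.

\medskip
\textbf{Step 4: There is no continuation.} Increasing $z^0$ decreases every $g_n$. By Step 2, $\eta^0$ is therefore convex near $t=1$, and so $\eta^0\ge1/3$ on some interval $[1,1+r]$. By (ii), all the constraints $g_n$ are strict on this interval.

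For $j\ge1$, the coordinate $\eta^j$ is constant on $(t_j,1]$, and its value satisfies the constraints of $B$ strictly. By Step 2, it remains constant on $[1,1+r]$. Since $\eta$ has unit speed and $\eta^0$ is convex,
\[
\eta_t=\gamma_1+(t-1)e_0\qquad\text{for }t\in[1,1+r].
\]
Take $p=\gamma_1-e_0\in X$. Then
\[
(D_p\circ\eta)'_-(1)=\lim_n\alpha_n=\tfrac12,\qquad(D_p\circ\eta)'_+(1)=1.
\]
This contradicts the semiconcavity of $D_p\circ\eta$. \qed

\end{document}
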